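\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Adm}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\U}{\mathrm{U}}

\begin{document}
\title{Microlocalization on the space of Hamiltonians}
\author{Claude}
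\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a closed symplectic manifold and $\Ham$ its space of time-dependent Hamiltonians. We consider sheaves on $\Ham\times\R$ whose microsupport obeys the first variation formula of the action, and we let $\cP$ be the free such sheaf on one section at $H=0$. Although this definition does not mention periodic orbits, we prove that $\cP$ is microsupported on the contractible ones. When $\omega(\pi_2M)$ is discrete, its microsupport is exactly the Lagrangian of capped orbits, and its microlocal type is a Thom spectrum over the space of cappings of given action. One obtains a filtered homotopy type of Floer's kind, over the sphere spectrum and free of all choices, without any hypothesis on $c_1$ or on holomorphic spheres. For aspherical $M$ we deduce an existence and uniqueness theorem: such a theory is determined by its microsupport and its unit.
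\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Sato's microlocalization and the microlocal theory of sheaves \cite{KS} live on a cotangent bundle. Kashiwara, Schapira, Ivorra and Waschkies \cite{KSIW} showed that microlocalization is governed by a kernel attached to a $1$-form, which therefore makes sense on any homogeneous symplectic manifold. This kernel is built from constant sheaves on shrinking truncated cones, and it sees only an infinitesimal neighborhood of the diagonal. The corresponding global problem is to attach to a symplectic manifold, intrinsically, sheaves which see its Hamiltonian dynamics.

For cotangent bundles this was done by Tamarkin \cite{T1} and by Guillermou, Kashiwara and Schapira \cite{GKS}. Weinstein manifolds are treated in \cite{NS}. For a closed manifold with integral symplectic form, Tamarkin \cite{T2} constructs a category with rational coefficients by a long obstruction argument; another approach is given in \cite{KPS}. On the side of holomorphic curves, Cohen, Jones and Segal \cite{CJS} asked for a stable homotopy type underlying Floer homology \cite{F}. On a general closed manifold, the known constructions need virtual techniques, and they give complex oriented objects \cite{AB} or chain complexes \cite{BX}. As for uniqueness, the closest result known to us is that of \cite{HLS}, which concerns spectral invariants of autonomous Hamiltonians on surfaces.

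Here we replace construction by a universal property. Let $M$ be a closed symplectic manifold and $\Ham=C^\infty([0,1]\times M)$. Each $x\in M$ defines a $1$-form on $\Ham$,
$$\vartheta_x(\delta H)=\int_0^1\delta H\bigl(s,\varphi_H^s(x)\bigr)\,ds .$$
Call a sheaf on $\Ham\times\R$ \emph{admissible} if every covector in its microsupport is a nonnegative multiple of some $\vartheta_x-dt$. For formal reasons there is a free admissible sheaf $\cP$ on one section over $\{0\}\times(0,\infty)$. Our main result, Theorem \ref{main}, computes $\cP$ microlocally: its singularities are the contractible periodic orbits, placed at their actions. If $\omega(\pi_2M)$ is discrete and $H$ is nondegenerate, then $\cP(H)$ is a filtered spectrum whose graded pieces are Thom spectra over spaces of cappings of the orbits of $H$.

If $M$ is aspherical, each orbit contributes a single cell. We then show that $\cP$ is, up to a constant sheaf, the only sheaf with this microsupport and with a unit (Theorem \ref{unique}). The Arnold inequalities for these manifolds, which are due to Floer, follow without any analysis.

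Two things are not proved here. We do not compare $\cP$ with a theory defined by holomorphic curves. For aspherical $M$, Theorem \ref{unique} reduces this to checking two axioms on that theory. Also, when $\omega(\pi_2M)\ne0$, we do not show that $\cP(H)$ stays nontrivial once the filtration is forgotten, so we do not recover the Arnold conjecture in general.

There are two sections. The first one shows that admissible sheaves microsupported over a small ball are the same as certain twisted sheaves on the frame bundle of $M$. In the second one we use this to identify $\cP$, locally on $M$ and modulo a small translation, with a sheaf induced from a truncated cone. Such cones are the building blocks of \cite{KSIW}. Sheaves on a group with a microsupport condition come from \cite{T1}. The family of Darboux balls and the reduction modulo a translation come from \cite{T2}. Floer theory with coefficients in chains on loop spaces is studied in \cite{BDHO}.

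\section{Admissible sheaves}

Throughout, $\kk$ is a nonzero connective commutative ring spectrum, for example a field, $\mathbb Z$, or the sphere spectrum.

\subsection{Review on microsupports}\label{review}

We write $\Sh(X)$ for the stable $\infty$-category of sheaves of $\kk$-modules on a manifold $X$. All functors are derived. The results of \cite{KS} and \cite{GKS} recalled below are stated there for complexes of modules; for their extension to our coefficients see \cite{RS,JT,J,NS}.

\begin{enumerate}[(A)]
\item The sheaves with microsupport in a given closed cone form a presentable subcategory, stable under limits and colimits. We use the estimates for proper direct images, non-characteristic inverse images and $\sHom$ of \cite[\S5.4, Cor.~6.4.5]{KS}.
\item A microsupport contained in a coisotropic submanifold is a union of its leaves \cite[\S6.5]{KS}. A homogeneous Hamiltonian isotopy, possibly with parameters, is quantized by a kernel which moves microsupports by the isotopy \cite[\S3]{GKS}.
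\item Suppose that, near a nonzero covector $q$, $\MS(F)$ lies in a conic Lagrangian submanifold $\Lambda$. Then $F$ has a \emph{type} at $q$, a $\kk$-module defined up to shift \cite[\S7.5]{KS}. It is locally constant along $\Lambda$ and vanishes if and only if $q\notin\MS(F)$. It is preserved by a non-characteristic restriction transversal to $\Lambda$, provided no other point of $\MS(F)$ has the same image as $q$. If $\Lambda$ meets a cotangent fiber cleanly, Sato's microlocalization of $F$ at the base point is locally constant on the intersection, and its stalk is the type.
\item If $G\in\Sh(X\times\R_s)$ has microsupport in $\{\sigma\ge0\}$, where $\sigma$ is dual to $s$, there is a \emph{continuation morphism} $G|_{s=1}\to G|_{s=0}$. Its fiber is the direct image of $G\otimes\kk_{(0,1]}$. For several parameters, these morphisms are compatible with composition. See \cite[\S4]{GKS}.
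\end{enumerate}

A sheaf $F$ on $Y\times\R_t$ will be called \emph{Lipschitz} if, locally on $Y$, there is a constant $C$ such that
$$\MS(F)\subset\{\lambda(\eta-dt)\,;\ \lambda\ge0,\ \eta\in T^*Y,\ |\eta|\le C\}.$$
Every map $Y'\times\R\to Y\times\R$ induced by a map $Y'\to Y$ is non-characteristic for $F$. For $m>0$, let $T_mF$ be the translate of $F$ by $m$ in the variable $t$. Applying (D) to the inverse image of $F$ by $t-sm$ gives a natural morphism $\tau_m\colon T_mF\to F$.

For $y\in Y$ and a smooth function $h$ defined near $y$, set
\begin{equation}\label{mh}
m_h(F)=\bigl(\Gamma_{\{t\le h\}}F\bigr)_{(y,h(y))}[1]\simeq\colim_\Sigma\ \Hom(\kk_\Sigma,F)[1].
\end{equation}
Here $\Sigma=\{h-\chi<t\le h\}$, where $\chi\ge0$ is a $C^1$-small bump function of small support with $\chi(y)>0$. These sets are lenses in the sense of \cite{GV}. They form a basis of neighborhoods of $(y,h(y))$ in $\{t\le h\}$, whence the isomorphism. Outside the zero section, $\MS(F)$ is the closed cone generated by the covectors $dh(y)-dt$ with $m_h(F)\ne0$.

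When $Y$ is a point, we write $\gr_cF$ for $m_h(F)$ with $h=c$. It is the graded piece at $c$ of the filtered module $c\mapsto\Gamma((c,\infty);F)$.

Finally, let $\mu_{y,c}F$ be Sato's microlocalization of $F$ at the point $(y,c)$, restricted to $\{\eta-dt\}\simeq T_y^*Y$ and shifted by $\dim Y+1$. By \cite[Thm.~6.7.1]{KS}, for a submanifold $Y'\ni y$,
\begin{equation}\label{mures}
\mu_{y,c}(F|_{Y'\times\R})\ \text{ is the direct image of $\mu_{y,c}F$ by }\ T_y^*Y\to T_y^*Y'.
\end{equation}

\subsection{Sheaves attached to the first variation}

By a \emph{smooth space} we mean a diffeological space. We only need spaces of smooth maps, whose \emph{plots} $Y\to S$ are the smooth families parametrized by manifolds. A sheaf on $S\times\R$ is an object $F=(F_Y)$ of the limit of the categories $\Sh(Y\times\R)$, taken over all plots along inverse images. Differential forms and conditions on the microsupport are understood plot by plot. If a sheaf on $\R_s\times S\times\R$ has no $ds$-component in its microsupport, it is an inverse image from $S\times\R$.

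Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and $\Ham=C^\infty([0,1]\times M)$. Our convention is $dH=-\iota_{X_H}\omega$. We denote the flow by $\varphi^s_H$ and set $\varphi_H=\varphi_H^1$. The \emph{action} of a periodic orbit capped by a disc $a$ is $\int H\,ds-\int a^*\omega$.

Regard the forms $\vartheta_x$ of the introduction as a single $1$-form $\vartheta$ on $\Ham\times M$, with no component along $M$. The first variation formula says that $\vartheta$ is the differential of the action along families of trajectories which are closed or have fixed end points, and that
\begin{equation}\label{dtheta}
d\vartheta=\mathrm{ev}^*\omega-\mathrm{pr}^*\omega,\qquad \mathrm{ev}(H,x)=\varphi_H(x),\quad \mathrm{pr}(H,x)=x.
\end{equation}

Let $H*K$ be the Hamiltonian which runs first $K$ and then $H$, after a fixed smooth change of time. Then $\vartheta_x(H*K)=\vartheta_x(K)+\vartheta_{\varphi_K(x)}(H)$. For a family of changes of time $H_y=\varrho_y'\,H(\varrho_y,\cdot)$ with fixed end points, the integrand defining $\vartheta_x(\partial_y)$ is the derivative of $\partial_y\varrho_y\cdot H(\varrho_y,\cdot)$ along the trajectory. Hence $\vartheta$ vanishes along such families.

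\begin{defn}
For a closed subset $Z\subset M$, let $\Adm_Z$ be the category of sheaves $F$ on $\Ham\times\R$ such that
$$\MS(F)\subset\{\lambda(\vartheta_x-dt)\,;\ \lambda\ge0,\ x\in Z\}.$$
The objects of $\Adm=\Adm_M$ are called admissible. We write $F(H)$ for the restriction of $F$ to $\{H\}\times\R$.
\end{defn}

Admissible sheaves are Lipschitz on each plot, and they are invariant under changes of time. In particular $F(H*0)\simeq F(H)$, as sheaves on $\Ham\times\R$.

\begin{lem}\label{limits}
The category $\Adm$ is presentable, and its limits and colimits are computed plot by plot.
\end{lem}

\begin{proof}
By (A), $\Adm$ is a limit of presentable categories along inverse images, which preserve colimits. These inverse images are non-characteristic, so they agree with exceptional inverse images up to an invertible twist. Hence they also preserve limits.
\end{proof}

A plot $Y\to\Ham$ is \emph{regular} if $x\mapsto\vartheta_x$ embeds $M$ into $T_y^*Y$ for each $y$. Every plot $(H_y)$ is a restriction of a regular one. Indeed, let $V\subset C^\infty(M)$ be a finite-dimensional subspace which embeds $M$ in $V^*$. Then $(y,v)\mapsto H_y+v\circ(\varphi^s_{H_y})^{-1}$ is regular near $v=0$.

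On a regular plot, a nonzero covector $\lambda(\vartheta_x-dt)$ determines $x$, and we say that it \emph{lies over} $x$. For $F\in\Adm$ and $H=H_y$, we may then view $\mu_{y,c}F_Y$ as a sheaf $\mu_{H,c}F$ on $M$. Two plots through $H$ are restrictions of the plot $H_y+H_{y'}-H$. So \eqref{mures} shows that $\mu_{H,c}F$ does not depend on the regular plot, and that
\begin{equation}\label{grmu}
\gr_cF(H)\simeq\Gamma(M;\mu_{H,c}F).
\end{equation}

\subsection{Localization on $M$}

For $f\in C^\infty(M)$ and $F\in\Adm$, let $F^f\in\Adm$ be the inverse image of $F$ by $H\mapsto H*f$. Let $f_0\le f_1$ be Poisson commuting functions, $f=f_1-f_0$, and let $G$ be the inverse image of $F$ by $(H,s)\mapsto H*(f_0+sf)$. Then
\begin{equation}\label{SSG}
\MS(G)\subset\{\lambda(\vartheta_x+f(x)\,ds-dt)\,;\ \lambda\ge0,\ x\in M\},
\end{equation}
and (D) gives a morphism $F^{f_1}\to F^{f_0}$. For $f_0=0$ and $f_1$ a constant $m$, \eqref{SSG} shows that $G$ is the inverse image of $F$ by $t-sm$, so this morphism is $\tau_m$.

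\begin{lem}\label{cone}
The cone of $F^{f_1}\to F^{f_0}$ belongs to $\Adm_{\supp f}$.
\end{lem}

\begin{proof}
Fix a plot. Let $h$ be such that $dh(y)\ne\vartheta_x$ for all $x\in\supp f$, and let $\Sigma$ be a small lens. The nonzero covectors of $\MS(\kk_\Sigma)$ have the form $\lambda(\eta-dt)$ with $\eta$ close to $dh(y)$. Let $N$ be the direct image on $\R_s$ of $\sHom(\kk_{\Sigma\times\R},G)$.

Suppose that $\sigma\,ds\in\MS(N)$ with $\sigma\ne0$. By (A) there are covectors as in \eqref{SSG}, with $\lambda_if(x_i)\to\sigma$, such that $\lambda_i(\vartheta_{x_i}-dt)$ differs by $o(1)$ from a covector of $\MS(\kk_\Sigma)$. For large $i$ we have $x_i\in\supp f$ and $\lambda_i$ bounded below. This is impossible when $\Sigma$ is small. Hence $N$ is constant.

Since the hypersurfaces $\{s=\text{const}\}$ are non-characteristic, $G\otimes\kk_{(0,1]}\simeq\sHom(\kk_{[0,1)},G)$. So the module of morphisms from $\kk_\Sigma$ to the fiber of $F^{f_1}\to F^{f_0}$ is $\Hom(\kk_{[0,1)},N)=0$. We conclude by \eqref{mh}.
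\end{proof}

\begin{lem}\label{tauzero}
For $F$ Lipschitz and $m>0$, the morphism $m_h(\tau_m)$ is zero on homotopy groups. Consequently, every nonzero covector of $\MS(F)$ belongs to $\MS(\cone\tau_m)$.
\end{lem}

\begin{proof}
Represent a class by $u\colon\kk_\Sigma[i]\to T_mF$, with $\Sigma$ of height less than $m$. By naturality, $\tau_m\circ u$ factors through $\tau_m\colon\kk_\Sigma[i]\to T_{-m}\kk_\Sigma[i]$. These two sheaves have disjoint supports.
\end{proof}

The next statement is what allows a universal property to control a microsupport.

\begin{prop}\label{orth}
Let $Z$ be a closed neighborhood of $x_0\in M$. Suppose that $C\in\Adm$ satisfies $\Hom(C,G)=0$ for all $G\in\Adm_Z$. Then, on regular plots, $\MS(C)$ has no covector over $x_0$.
\end{prop}

\begin{proof}
Choose $0\le f\le1$ supported in $Z$ and equal to $1$ near $x_0$. By Lemma \ref{cone} and the hypothesis, the morphism from $C$ to the cone of $C^f\to C$ is zero. Thus $C^f\to C$ has a section.

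Let $dh-dt$ be close to a covector over $x_0$. Lemma \ref{cone}, applied to $f\le1$, shows that $m_h(C^1)\to m_h(C^f)$ is an isomorphism. Hence $m_h(\tau_1)\colon m_h(C^1)\to m_h(C)$ is surjective on homotopy groups. By Lemma \ref{tauzero}, $m_h(C)=0$.
\end{proof}

\subsection{A propagation theorem}\label{secprop}

We need a twisted form of the theorem of \cite{GKS}. Let $D\subset\R^{2n}$ be an open ball centered at $0$, with its standard form $\omega_D$, and let $R$ be smaller than its radius. Suppose given:
\begin{itemize}
\item a locally trivial bundle of smooth spaces $p\colon E\to B$ over a manifold, and a $1$-form $\alpha$ on $E$ such that $d\alpha$ comes from $B$;
\item a smooth space $S$ and $1$-forms $\beta_w$ on $S\times B$, depending smoothly on $w\in D$, such that $w\mapsto\beta_w|_{T_bB}$ is an embedding at each point of $S\times B$;
\item a map $X$ from $S\times B\times D$ to a symplectic $2n$-manifold such that
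\begin{equation}\label{structure}
d(\alpha+\beta)=X^*\omega-\omega_D\quad\text{on }S\times E\times D.
\end{equation}
\end{itemize}
Let $\cS(S\times E)$ be the category of sheaves on $S\times E\times\R$ with microsupport in
\begin{equation}\label{coiso}
\{\lambda(\alpha+\beta_w-dt)\,;\ \lambda\ge0,\ |w|\le R\}.
\end{equation}
A \emph{characteristic} is a curve in $S\times E\times D\times\R$ along which $X$ and $w$ are constant and $\alpha+\beta-dt$ vanishes.

\begin{lem}\label{local}
Let $U\subset B$ be a contractible open set over which $E\simeq U\times\Phi$, and let $\alpha_U$ be a primitive of $d\alpha$ on $U$. Then $\cS(S\times E|_U)$ is the category of sections of a local system of categories on the homotopy type of $\Phi$. Its fiber is $\cS(S\times U)$, defined with $\alpha_U$. Its monodromy is the translation in $t$ by the periods of $\alpha$ on $\Phi$.
\end{lem}

\begin{proof}
It suffices to use plots $U\times Y\to U\times\Phi$ with $Y$ contractible. On such a plot $\alpha-\alpha_U=dc$, with $c$ unique up to a constant. In the coordinate $t-c$, the covectors \eqref{coiso} have no component along $Y$. So the category attached to this plot is equivalent to $\cS(S\times U)$, and changing $c$ changes the equivalence by a translation. Now take the limit over $Y$.
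\end{proof}

\begin{prop}\label{propagation}
Suppose that $S$ contracts smoothly to a point $s_0$. Suppose also that $B$ is compact, or that $E=B=\R^{2n}$ and $\beta$ is invariant under translations of $B$. Then the restriction
$$\cS(S\times E)\to\cS(\{s_0\}\times E)$$
is an equivalence. Outside the zero section, the microsupport of an object is the union of the characteristics issued from the microsupport of its restriction.
\end{prop}

\begin{proof}
(a) It is enough to treat $S=\R\times Y$, with $Y$ a manifold, and the restriction to any $\{s\}\times Y$. Indeed, let $\kappa\colon\R\times S\to S$ be a contraction, with $\kappa_1=\mathrm{id}$ and $\kappa_0=s_0$, and pull the data back by $\kappa$. Passing to the limit over the plots of $S$, the restrictions to $s=0$ and $s=1$ are then equivalences. The functor $\kappa^*$ is a section of the second, so it is an equivalence. The target of the first is $\cS(\{s_0\}\times E)$, because $S$ is contractible. The new assertion is local on $Y$, so all the bounds below may be taken uniform in $Y$.

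(b) Work over an open set $U$ as in Lemma \ref{local}. Let $N$ be the dimension of $\R\times Y\times U\times\R$. The covectors $\lambda(\alpha_U+\beta_w-dt)$, with $\lambda>0$ and $w\in D$, form a submanifold $\mathcal C$ of dimension $N+2n+1$. By \eqref{structure} and the embedding hypothesis, $X$ is a submersion in the variable $b$. The symplectic form restricts on $\mathcal C$ to
$$d\lambda\wedge(\alpha_U+\beta-dt)+\lambda(X^*\omega-\omega_D),$$
which has rank $4n+2$. Its kernel has dimension $N-2n-1=\operatorname{codim}\mathcal C$. Thus $\mathcal C$ is coisotropic, and its leaves are swept out by the characteristics.

Choose a function $h$ on $\R\times Y\times T^*B$, compactly supported in the fibers, such that $h(s,y,b,\beta_w|_{T_bB})=\beta_w(\partial_s)$ for $w$ in a neighborhood of $\{|w|\le R\}$. Take it translation invariant when $B=\R^{2n}$. If $\zeta$ denotes the covector along $B$, then the function $\sigma-\lambda h(s,y,b,\zeta/\lambda-\alpha_U)$ vanishes on that part of $\mathcal C$. Its Hamiltonian flow therefore follows characteristics and preserves \eqref{coiso}. Let $c$ be larger than the speed of this flow in $B$.

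(c) For an open set $O\Subset U$, set
$$\Delta(O)=\{(s,b)\,;\ |s|<\delta,\ \operatorname{dist}(b,B\setminus O)>c|s|\}.$$
We claim that restriction from $Y\times\Delta(O)\times\R$ to $Y\times O\times\R$ is an equivalence on sheaves satisfying \eqref{coiso}.

It is essentially surjective: extend a sheaf by zero and apply the kernel of \cite{GKS} for the above flow, cut off outside $O$ and with $Y$ as parameter. The microsupport created over $\partial O$ does not reach $\Delta(O)$.

It is fully faithful. The homogeneous function $\lambda h$ is Lipschitz in $(\zeta,\lambda)$. So for two objects $G,G'$, the estimate (A) gives
\begin{equation}\label{homest}
\MS\bigl(\sHom(G,G')\bigr)\subset\{|\sigma|\le c|\zeta|+c'|\tau|\},
\end{equation}
where $\tau$ is dual to $t$ and $c'$ is a constant. Hence $\sHom$ commutes with the restriction to $s=0$. By the non-characteristic deformation lemma, its sections over $Y\times\Delta(O)\times\R$ are its sections over $Y\times O\times\R$.

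(d) Restriction commutes with translations in $t$. By Lemma \ref{local}, the claim of (c) therefore holds for $E|_O$. We have $\Delta(O\cap O')=\Delta(O)\cap\Delta(O')$, and for a suitable cover $(O_i)$ of $B$ and small $\delta$, the sets $\Delta(O_i)$ cover $(-\delta,\delta)\times B$. By descent, the restriction from $|s|<\delta$ to $s=0$ is an equivalence. The same holds around every value of $s$, for all sufficiently small $\delta$, locally uniformly in $s$. This proves the first assertion. The second follows from (b) and (B).
\end{proof}

\subsection{Sheaves microsupported over a ball}\label{secball}

Fix $x_0\in M$ and a Darboux chart centered at $x_0$. Choose a compatible almost complex structure which is standard near $x_0$, and let $B\to M$ be the bundle of unitary frames. Let $b_0$ be the standard frame at $x_0$. Moser's argument, applied to the exponential maps, gives a smooth family of symplectic embeddings
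$$\phi_b\colon\{|w|<2\rho\}\to M\qquad(b\in B),$$
where $\phi_b(0)$ is the base point of $b$. Write $D=\{|w|<\rho\}$. For $\rho$ small we may assume that, over the ball $O=\{|z|<\rho\}$ of the chart, $B=O\times\U(n)$ and $\phi_{(z,u)}(w)=z+uw$.

For $\dot b\in T_bB$, let $w\mapsto\theta_w(\dot b)$ be the Hamiltonian of the vector field $\phi_b^*(\partial_{\dot b}\phi_b)$ which vanishes at $w=0$. Since $B\to M$ is a submersion, $w\mapsto\theta_w\in T_b^*B$ is an embedding of $D$ when $\rho$ is small.

Let $\Pi$ be the space of smooth paths $\gamma$ in $B$ starting at $b_0$, and $p(\gamma)=\gamma(1)$. This is a locally trivial bundle, as one sees by dragging paths by isotopies of $B$. Choose a cut-off function $\chi$ on $\{|w|<2\rho\}$ equal to $1$ on $D$, and define $g\colon\Pi\to\Ham$ by
$$g_\gamma\bigl(s,\phi_{\gamma(s)}(w)\bigr)=\chi(w)\,\theta_w(\dot\gamma(s)),$$
extended by zero. The flow of $g_\gamma$ carries $\phi_{b_0}(w)$ to $\phi_{\gamma(s)}(w)$ for $w\in D$. We identify $D$ with $\phi_{b_0}(D)\subset M$.

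Set $\alpha=g^*\vartheta_{x_0}$. Since $g_\gamma$ vanishes along the projection $\bar\gamma$ of $\gamma$ to $M$, we have
\begin{equation}\label{alpha}
\alpha(\delta\gamma)=\int_0^1\omega(\dot{\bar\gamma},\delta\bar\gamma)\,ds,\qquad g^*\vartheta_w=\alpha+p^*\theta_w\quad(w\in D).
\end{equation}
For the second formula, note that both sides agree at $w=0$ and have the same derivative in $w$ by \eqref{dtheta}.

Thus $\Pi\to B$, with $\beta=\theta$ and $S$ a point, satisfies the hypotheses of \S\ref{secprop}. Fix $R<\rho$ and let $D_R\subset D$ be the closed ball of radius $R$.

\begin{thm}\label{equiv}
The functor $g^*\colon\Adm_{D_R}\to\cS(\Pi)$ is an equivalence.
\end{thm}

\begin{proof}
Consider the map $e\colon\Ham\times\Pi\to\Ham$, $e(H,\gamma)=H*g_\gamma$. We have $e^*\vartheta_w=\alpha+\beta_w$, where $\beta_w=\theta_w+\vartheta_{\phi_b(w)}$ is a form on $\Ham\times B$. By \eqref{dtheta}, the identity \eqref{structure} holds with $X=\varphi_H(\phi_b(w))$. Proposition \ref{propagation} shows that restriction to $H=0$ is an equivalence $\cS(\Ham\times\Pi)\to\cS(\Pi)$. Let
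$$\Theta\colon\cS(\Pi)\simeq\cS(\Ham\times\Pi)\to\Adm_{D_R}$$
be its inverse followed by restriction to the constant path.

For $F\in\Adm_{D_R}$, the extension of $g^*F$ is $e^*F$. Hence $\Theta g^*F\simeq F$.

Conversely, let $G\in\cS(\Ham\times\Pi)$. The homotopy $\gamma\mapsto(g_{\gamma|[s,1]},\gamma|_{[0,s]})$ joins $(g_\gamma,\text{const})$ to $(0,\gamma)$. Its composition with $e$ is a family of changes of time of $g_\gamma$. So the inverse image of $G$ has no $ds$-component in its microsupport, and $g^*\Theta\simeq\mathrm{id}$.
\end{proof}

\section{The universal sheaf}

\subsection{The sheaf $\cP$}

By Lemma \ref{limits}, the functor $F\mapsto\Gamma((0,\infty);F(0))$ on $\Adm$ is accessible and preserves limits. It is therefore corepresentable.

\begin{defn}
The universal sheaf of $M$ is the object $\cP\in\Adm$ such that
$$\Hom(\cP,F)\simeq\Gamma((0,\infty);F(0))\qquad(F\in\Adm).$$
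The section corresponding to the identity of $\cP$ is called the unit.
\end{defn}

For a plot $Y$, let $\Lambda_Y$ be the set of covectors $\lambda(\vartheta_x-dt)$ at $(y,t)$, with $\lambda>0$, such that $x$ is the initial point of a contractible $1$-periodic orbit of $H_y$ and $t$ is the action of one of its cappings.

If $Y$ is regular, \eqref{dtheta} shows that $y\mapsto\varphi_{H_y}(x)$ is a submersion, so that the equation $\varphi_{H_y}(x)=x$ is transversal. If moreover $\omega(\pi_2M)$ is discrete, then $\Lambda_Y$ is a conic Lagrangian submanifold, closed outside the zero section.

Let $\Omega_0^2M$ be the space of based maps $S^2\to M$ of zero symplectic area. By a \emph{Thom spectrum} over a space we mean the colimit of a local system whose stalks are shifts of $\kk$.

\begin{thm}[Microlocal structure of $\cP$]\label{main}
Let $M$ be a closed connected symplectic manifold.
\begin{enumerate}[\rm(i)]
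\item For every plot $Y$, $\MS(\cP_Y)$ is contained in the union of $\overline{\Lambda_Y}$ and the zero section.
\item Suppose that $\omega(\pi_2M)$ is discrete. There is a nonzero Thom spectrum $\mathbf T$ over $\Omega_0^2M$ such that, for every regular plot $Y$, the sheaf $\cP_Y$ has type $\mathbf T$ at every point of $\Lambda_Y$.
\end{enumerate}
\end{thm}

The proof occupies the next two subsections.

\subsection{The local model}

We keep the notations of \S\ref{secball}. Let $0<r\ll\rho$, and set
$$R=5r,\qquad m=r^2,\qquad \cP_m=\cone(\tau_m\colon T_m\cP\to\cP).$$
By the definition of $\cP$,
\begin{equation}\label{HomPm}
\Hom(\cP_m,F)\simeq\Hom(\kk_{(0,m]},F(0))\qquad(F\in\Adm).
\end{equation}
We construct in three steps a sheaf which has the same property for $F\in\Adm_{D_r}$.

\smallskip
\emph{The cone.} Let $\Pi_0$ be the space of smooth paths in $\U(n)$ starting at $1$. Define
$$j\colon O\times\Pi_0\to\Pi,\qquad j(z,u_\bullet)(s)=(sz,u_s).$$
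It is a morphism of bundles over $O\times\U(n)$. Writing $u=u_1$, we have
$$j^*\alpha=\tfrac12\omega(z,dz),\qquad \theta_w=\omega(uw,dz)+\tfrac12\omega(uw,du\cdot w),\qquad X=z+uw.$$
These formulas make sense for all $z\in\R^{2n}$. With $\lambda_0=\frac12\omega(z,dz)$, one finds
$$j^*\alpha+\theta=X^*\lambda_0-w^*\lambda_0+\tfrac12\,d\,\omega(uw,z).$$
So the characteristics are the curves along which
\begin{equation}\label{flat}
z+uw,\qquad w,\qquad t-\tfrac12\omega(uw,z)\qquad\text{are constant.}
\end{equation}
We call \emph{slice} the locus where $u_\bullet$ is the constant path. On it, consider the truncated cone
$$Z=\{(z,t)\,;\ 4r|z|<t\le m+2r|z|\}\subset\{|z|\le r/2,\ 0\le t\le2r^2\}.$$
It is the difference of the convex open sets $A=\{t>4r|z|\}$ and $A'=A\cap\{t>m+2r|z|\}$. Hence $\MS(\kk_Z)$ consists of covectors $\lambda(\zeta-dt)$ with $|\zeta|\le4r$, and these have the form \eqref{coiso}.

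\smallskip
\emph{Rotation.} Apply Proposition \ref{propagation} with $S=\Pi_0$ and $E=B=\R^{2n}$. The sheaf $\kk_Z$ extends to $W_0\in\cS(\Pi_0\times\R^{2n})$. By \eqref{flat}, $W_0$ is locally constant outside the set
\begin{equation}\label{box}
\{|z|\le11r,\ |t|\le40r^2\}.
\end{equation}
It vanishes there, since it does on the slice.

\smallskip
\emph{Induction.} Over $O\times\U(n)$, the functor $j^*$ has a left adjoint $j_\sharp$. Indeed, in the local description of Lemma \ref{local}, $j^*$ is the restriction along the map of fibers $\Omega\U(n)\to\Omega B$. Its left adjoint is the colimit over the homotopy fibers of this map. This commutes with shrinking $U$, so the local adjoints glue. By \eqref{box}, we may extend $j_\sharp W_0$ by zero to an object
$$W\in\cS(\Pi).$$

The unit of the adjunction, restricted to the point $z=0$ of the slice, is a morphism $\kk_{(0,m]}\to(\Theta W)(0)$. By \eqref{HomPm} it defines
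$$v\colon\cP_m\to\Theta W.$$

\begin{prop}\label{model}
On regular plots, the microsupport of the cone of $v$ has no covector over $x_0$.
\end{prop}

\begin{proof}
By Proposition \ref{orth}, it suffices to show that $\Hom(v,G)$ is an isomorphism for $G\in\Adm_{D_r}$. Let $N$ be the restriction of $j^*g^*G$ to the slice. Then $\Hom(v,G)$ is the composition
$$\Hom(\Theta W,G)\xrightarrow{\ 1\ }\Hom(W_0,j^*g^*G)\xrightarrow{\ 2\ }\Hom(\kk_Z,N)\xrightarrow{\ 3\ }\Hom(\kk_{(0,m]},G(0)).$$
The first arrow is an isomorphism by Theorem \ref{equiv} and adjunction.

For the second, let $Y\to\Pi_0$ be a plot. By \eqref{box}, the sheaf $\sHom(W_0,j^*g^*G)$ on $Y\times O\times\R$ has proper support over $Y$. As in \eqref{homest}, the component along $Y$ of a covector in its microsupport is bounded by a multiple of the components along $O\times\R$. So its direct image on $Y$ is locally constant and compatible with changes of plot. Since $\Pi_0$ is contractible, the second arrow is an isomorphism.

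For the third, note that over $|z|<r$ the covectors of $\MS(N)$ have the form $\lambda(\zeta-dt)$ with $|\zeta|\le|z|/2+r<2r$. Pull $N$ back by a $1$-Lipschitz smooth map $\R^{2n}\to\{|z|<r\}$ equal to the identity near $\{|z|\le r/2\}$. We may thus assume that this bound holds on all of $\R^{2n}\times\R$. Let $\Gamma_0=\{t\ge2r|z|\}$. By \cite[Props.~3.5.3, 5.2.3]{KS}, $N$ has the same sections on a convex open set and on its sum with $\Gamma_0$. Moreover, its sections on $\{t>c+2r|z|\}$ are those of $N|_{z=0}=G(0)$ on $(c,\infty)$. Now
$$A+\Gamma_0=\{t>2r|z|\},\qquad A'+\Gamma_0=\{t>m+2r|z|\},$$
and $\kk_Z=\cone(\kk_{A'}\to\kk_A)$. So the third arrow is an isomorphism.
\end{proof}

\begin{lem}\label{SSW}
On a regular plot, let $q\in\MS(\Theta W)$ be a covector over $x_0$, based at $(H,t)$. Then $|\varphi_H(x_0)|\le r/2$ in the chart. Moreover, the trajectory of $x_0$, closed up by a segment, is contractible, and the distance from $t$ to the set of actions of its cappings is at most $5r^2$.
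\end{lem}

\begin{proof}
Let $Q$ be the set of $(H,w,t)\in\Ham\times D_R\times\R$ such that $|\varphi_H(w)-w|\le r/2$, the trajectory of $w$ closed up by a segment is contractible, and $t$ is at distance at most $5r^2$ from the set of its actions. This set is closed.

Along a characteristic of $\Ham\times\Pi$, the trajectory of $w$ under $H*g_\gamma$ has fixed end points, and $t$ varies as its action. So the condition $(H*g_\gamma,w,t)\in Q$ is constant along characteristics, including those contained in the fibers of $p$.

The condition holds on $\MS(\kk_Z)$. Indeed, there the trajectory is the segment from $w$ to $w+z$, its action is $\omega(w,z)$, and $|\omega(w,z)|\le5r^2/2$, while $0\le t\le 2r^2$. By Proposition \ref{propagation}, it holds on $\MS(W_0)$. Locally, $W$ is a colimit of sheaves obtained from $W_0$ by transport along characteristics in the fibers of $p$. So the condition holds on $\MS(W)$ by (A). By Proposition \ref{propagation} again, it holds for the extension of $W$ to $\Ham\times\Pi$, and hence for its non-characteristic restriction $\Theta W$.
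\end{proof}

\subsection{Proof of the main theorem}\label{secproof}

(i) We may assume that $Y$ is regular. Let $q\in\MS(\cP_Y)$ be a nonzero covector based at $(H,t)$. It lies over some point of $M$, which we take as $x_0$. For every small $r$, we have $q\in\MS(\cP_m)$ by Lemma \ref{tauzero}, hence $q\in\MS(\Theta W)$ by Proposition \ref{model}. Letting $r\to0$ in Lemma \ref{SSW} gives $q\in\overline{\Lambda_Y}$.

\smallskip
(ii) By (i) and (C), $\cP$ has a type at each capped orbit, and this type does not depend on the regular plot. A capping gives a homotopy of loops from the orbit to the constant loop at $x_0$. The Hamiltonians having a given loop as a trajectory form a nonempty affine space, so this homotopy lifts to a path of capped orbits ending at $(H,x,t)=(0,x_0,0)$. Such a path lies in a regular plot. It is therefore enough to compute the type at this last point.

Take $r$ so small that $80r^2$ is less than every positive element of $\omega(\pi_2M)$. Consider the plot $(z,v)\mapsto g_{j(z,1)}+v$ on $O\times V$, which is regular near the origin, and let $q=\vartheta_{x_0}-dt$ at $z=v=t=0$. By (i), $q\notin\MS(T_m\cP)$. So Proposition \ref{model} shows that $\cP\to\Theta W$ is an isomorphism microlocally at $q$.

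The restriction to $v=0$ is transversal to $\Lambda$ at $q$, because the fixed point equation can be solved for $z$. Also, $q$ is the only covector of $\MS(\Theta W)$ which restricts to $-dt$, because $\theta_w|_{z\text{-directions}}$ determines $w\in D_R$. By (C) and $g^*\Theta W\simeq W$, the type of $\cP$ is thus the type at $(0,0;-dt)$ of the restriction of $W$ to the slice.

The homotopy fiber of $\Omega\U(n)\to\Omega B$ over the constant loop is $\Omega^2M$. For $a\in\Omega^2M$, let $W_0^a$ be the restriction of $W_0$ to the corresponding loop in $\U(n)$. By \eqref{alpha}, the integral of $\alpha$ along the corresponding path in $\Omega B$ is $\omega(a)$, for a suitable orientation of $S^2$. Hence, near $z=0$,
\begin{equation}\label{Wslice}
W|_{\text{slice}}\simeq\colim_{a\in\Omega^2M}\ T_{\omega(a)}W_0^a .
\end{equation}
By \eqref{box}, only the terms with $\omega(a)=0$ contribute near $t=0$.

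Near $(0,0;-dt)$, the microsupport of $\kk_Z$ is the cotangent fiber at the vertex, and its type is $\kk$. By \eqref{flat}, transport along a loop of $\U(n)$ brings this microsupport back to itself. By (C), each $W^a_0$ has type $\kk$ there. Fix a test function $h$ with $h(0)=0$ and $dh(0)=0$. On sheaves whose microsupport near this covector lies in the cotangent fiber, $m_h$ computes the type and commutes with colimits. So the type of $\cP$ is the Thom spectrum
$$\mathbf T=\colim_{a\in\Omega_0^2M}m_h(W_0^a).$$
This local system comes from $\Omega\U(n)$, whose components are simply connected. Therefore the summand of $\mathbf T$ given by the component of the constant sphere has lowest homotopy group $\pi_0\kk$, and $\mathbf T\neq0$. \qed

\subsection{Filtered homotopy types}

For $H\in\Ham$, consider the filtered $\kk$-module $c\mapsto\Gamma((c,\infty);\cP(H))$. It depends on nothing but $(M,\omega)$ and $H$.

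\begin{cor}\label{filtered}
Suppose that $\omega(\pi_2M)$ is discrete.
\begin{enumerate}[\rm(i)]
\item If $H$ is nondegenerate, the filtration is locally constant outside the action spectrum. The piece $\gr_c\cP(H)$ is a direct sum of shifts of $\mathbf T$, one for each contractible $1$-periodic orbit which has a capping of action $c$.
\item For $H\le K$ there are morphisms $\cP(K)\to\cP(H)$, compatible with composition. If $|H-K|\le m$, then $\cP(H)$ and $\cP(K)$ are $m$-interleaved.
\item For $H$ of mean zero, $\cP(H)$ depends, up to isomorphism, only on the class of the flow in the universal cover of $\operatorname{Ham}(M,\omega)$.
\end{enumerate}
\end{cor}

\begin{proof}
Nondegeneracy means that $\Lambda_Y$ meets the cotangent fibers over $H$ cleanly, along finitely many rays. So (i) follows from Theorem \ref{main}, (C) and \eqref{grmu}. For (ii), apply (D) to the segment from $H$ to $K$, and then to $H\le K+m\le H+2m$. For (iii), consider a family of Hamiltonians of mean zero with the same time-one map. By \eqref{dtheta}, $\vartheta_x$ does not depend on $x$ along this family. Its mean over $M$ is zero, so it vanishes.
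\end{proof}

\subsection{A uniqueness theorem}

In this subsection $M$ is aspherical, that is, $\pi_iM=0$ for $i\ge2$. For $F\in\Adm$, a section $\xi\in\Gamma((0,\infty);F(0))$ has an image in $\gr_0F(0)$. By \eqref{grmu}, this image is a morphism $\kk_M\to\mu_{0,0}F$.

\begin{defn}
A Floer sheaf is a sheaf $F$ on $\Ham\times\R$, together with a section $\xi\in\Gamma((0,\infty);F(0))$, satisfying the following two axioms.
\begin{enumerate}[\rm(F1)]
\item For every plot $Y$, $\MS(F_Y)$ lies in the union of $\Lambda_Y$ and the zero section.
\item The morphism $\kk_M\to\mu_{0,0}F$ defined by $\xi$ is an isomorphism.
\end{enumerate}
\end{defn}

The first axiom says that the theory is generated by contractible periodic orbits and filtered by their actions. The second says that for $H=0$ it is the cohomology of $M$, with $\xi$ as unit. For $a<b$, denote by $F^{(a,b]}(H)$ the cone of the restriction $\Gamma((a,\infty);F(H))\to\Gamma((b,\infty);F(H))$.

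\begin{thm}\label{unique}
Let $M$ be a closed aspherical symplectic manifold.
\begin{enumerate}[\rm(i)]
\item The sheaf $\cP$, with its unit, is a Floer sheaf.
\item For every Floer sheaf $(F,\xi)$, the morphism $\cP\to F$ defined by $\xi$ has constant cone. In particular $\cP^{(a,b]}(H)\simeq F^{(a,b]}(H)$ for all $H$, $a$, $b$, compatibly with continuation morphisms.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Axiom (F1) is Theorem \ref{main} (i). We check (F2) at an arbitrary point $x_0$. As in \S\ref{secproof}, $\mu_{0,0}\cP\to\mu_{0,0}\Theta W$ is an isomorphism near $x_0$. The target is supported in $D_R$, so by \eqref{mures} it may be computed on the slice.

Since $\Omega^2M$ is contractible, \eqref{Wslice} gives $W|_{\text{slice}}\simeq\kk_Z$ near $z=0$. Near the vertex, $Z$ is the open convex cone $A$. Its microlocalization is the constant sheaf on the disc $\{|\zeta|\le4r\}$, by \cite[Lemma 3.7.10]{KS}. By the definition of $v$, the unit of $\cP$ goes to the generator of $\gr_0\kk_{(0,m]}\simeq\kk$, which is the module of global sections of this constant sheaf. Its germ at $\zeta=0$, which corresponds to $x_0$, is therefore a generator.

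(ii) The cone $C$ satisfies (F1), and $\mu_{0,0}C=0$ by (i) and (F2). On a regular plot, $\Lambda_Y$ meets the cotangent fiber at $(H,t)=(0,0)$ cleanly, along the cone over $M$. By (C), the type of $C$ vanishes there. We saw in \S\ref{secproof} that any two capped orbits are joined by a path, so the type vanishes everywhere. Thus $C$ is locally constant on all plots, and it is constant since $\Ham\times\R$ is contractible.
\end{proof}

\begin{cor}
Let $M$ be closed and aspherical, and let $H$ be nondegenerate. Then $\Gamma(M;\kk)$ is a finite cell $\kk$-module with exactly one cell for each contractible $1$-periodic orbit of $H$.
\end{cor}

\begin{proof}
The actions of the orbits of $sH$, for $0\le s\le1$, lie in a bounded interval. So for $c$ large, (F1) shows that $\cP^{(-c,c]}(sH)$ does not depend on $s$. For $s=0$ it is $\Gamma(M;\kk)$, by (F2) and \eqref{grmu}. For $s=1$ it has the required cells, by Corollary \ref{filtered} (i), since here $\mathbf T$ is a shift of $\kk$.
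\end{proof}

When $\kk$ is a field, this gives the Arnold inequalities. When $\kk$ is the sphere spectrum, it decomposes the Spanier--Whitehead dual of $M_+$ into cells indexed by the contractible periodic orbits.

\end{document}
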